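\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{THEOREM}
\newtheorem{prop}{PROPOSITION}
\newtheorem{lem}{LEMMA}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Pm}{{\mathbb P}}
\newcommand{\El}{{\mathsf E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{A polaron with infinite mass renormalization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the ultraviolet cut-off $\Lambda$ from a polaron model that is
critical, in the sense that the mass of the particle needs an infinite
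renormalization. The particle emits and absorbs nonrelativistic bosons at its
own position, in four space dimensions. For every coupling constant $\alpha$,
the effective mass and the Euclidean correlation functions converge if the
bare mass tends to zero like $(4\alpha\ln\Lambda)^{-1/2}$, with suitable
corrections of lower order. The limit is non-Gaussian and asymptotically free.
In a slowly varying potential it has the spectral lines of a Schr\"odinger
particle with the renormalized mass. The same results hold, with a different
power of the logarithm, for a particle that moves in three dimensions.
\end{abstract}

\section{Introduction}

The mass in the Hamiltonian of a particle coupled to a quantized field is not
the mass that is measured. Renormalization theory makes two claims about this.
First, the theory has a limit as the cut-off is removed, provided the bare mass
is adjusted along the way. Second, the spectral lines of the limit in a weak
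potential are those of the Schr\"odinger equation with the physical mass. Lieb
and Seiringer \cite{LS} pointed out that no such non-perturbative derivation
of the hydrogen spectrum is known in quantum electrodynamics. They proved the
second claim for the ground state of Fr\"ohlich's polaron, a model free of
divergences. Our purpose is to verify both claims in a model of the same type
in which the mass renormalization is infinite.

Cut-offs have been removed from particle--field models since the work of
Nelson \cite{Ne} and Gross \cite{Gr}. Lampart treated the point coupling to
nonrelativistic bosons in three dimensions \cite{La1}, and then the entire
subcritical, or super-renormalizable, range \cite{La2}. In these constructions
an infinite energy is subtracted, but the bare mass stays fixed. Where the
effective mass diverges, the non-perturbative results that we know of are
negative. At fixed bare parameters the mass shell of the one-particle Yukawa
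model becomes flat \cite{DP}. In spinless nonrelativistic QED no choice of the
bare mass keeps the effective mass finite, as was anticipated by Lieb and Loss
\cite{LL} and recently proved by Futakuchi \cite{Fu}.

We consider the point coupling of \cite{La1} in its critical dimension, which
is four. Here recoil makes renormalization possible. A light particle needs a
lot of kinetic energy to emit a boson, so that the effective coupling is
$\alpha m^2$ rather than $\alpha$. As the bare mass $m$ is lowered to
compensate for the growing cut-off, the theory becomes weakly coupled at short
distances. It is asymptotically free, like the Gross--Neveu model constructed
in \cite{GK,FMRS}. Unlike those constructions, ours needs no small coupling at
large distances.

We use the description of the polaron path measure as a mixture of Gaussian
measures, due to Mukherjee and Varadhan \cite{MV} (see also \cite{BP}), and
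the FKG property of this mixture, which was exploited in \cite{BMSV}. The new
ingredient is a Callan--Symanzik equation with a summable error. Because of
the FKG property, its proof involves only the scales near the cut-off. What is
left open is discussed in Section~\ref{sec:end}.

\section{The Model and the Main Results}

Let $\F$ be the bosonic Fock space over $L^2(\R^4)$, and let the particle move
in $\R^d\subset\R^4$, with $1\le d\le 4$. The basic case is $d=4$. For $d=3$,
one can regard the last component of $k$ as a label for a continuum of
branches of a three-dimensional field. On $L^2(\R^d)\otimes\F$ we consider
\begin{equation}\label{ham}
H=\frac{p_x^2}{2m}+\int_{\R^4}\Big(1+\frac{k^2}2\Big)a_k^\dagger a_k\,dk
+\frac{\sqrt\alpha}{2\pi}\int_{\R^4}e^{-k^2/4\Lambda^2}
\big(e^{-ikx}a_k^\dagger+e^{ikx}a_k\big)\,dk .
\end{equation}
Let $P_f$ be the component of the field momentum in $\R^d$, and let $E(P)$ be
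the lowest energy at total momentum $p_x+P_f=P$. The effective mass $M$ is
defined by $E(P)=E(0)+P^2/2M+o(P^2)$.

For finite $\Lambda$ the following facts are standard \cite{Sp,Mo,DS}. The
energy $E(0)$ is a simple, isolated eigenvalue of the fiber Hamiltonian, with
normalized eigenvector $\Phi_0$. The associated path measure $\Pm$ is the
limit, as $S\to\infty$, of two-sided Brownian motion with $x_0=0$ and variance
$|t|/m$ per component, weighted with
\begin{equation}\label{W}
\exp\iint_{-S<s<t<S}W(x_t-x_s,t-s)\,ds\,dt,\qquad
W(x,\tau)=\frac{\alpha\,e^{-\tau}}{(\tau+\eps)^2}\,e^{-|x|^2/2(\tau+\eps)} .
\end{equation}
Here and below, $\eps=\Lambda^{-2}$. For the dressed states
$\Psi_f=f(x)e^{-ixP_f}\Phi_0$ and for bounded $V$,
\begin{equation}\label{FK}
\langle\Psi_f|e^{-t(H-E(0)+V)}\Psi_f\rangle
=\int_{\R^d}\E\Big[\overline{f(x)}\,e^{-\int_0^tV(x+x_s)ds}f(x+x_t)\Big]dx .
\end{equation}
Finally,
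\begin{equation}\label{mass}
\frac1M=\lim_{T\to\infty}\frac{\E|x_T|^2}{d\,T}.
\end{equation}
The model is critical because, for $\eps=0$ and apart from the factor
$e^{-\tau}$, both $W\,ds\,dt$ and Brownian motion are invariant under
$(x,t)\mapsto(ax,a^2t)$.

Our first result is the existence of the continuum limit. We write $A\sim B$
if $A/B\to1$.

\begin{thm}\label{t1}
For every $\alpha>0$ there are a countable set $\mathcal N\subset\R$ and a
continuous decreasing function $Y(m)$, defined for small $m$, with
$Y(m)\sim\frac2{d\alpha}m^{-d/2}$ as $m\to0$, such that the following holds.
If $\Lambda\to\infty$ and $m\to0$ in such a way that
\begin{equation}\label{traj}
\ln\Lambda^2-Y(m)\to\theta\in\R\setminus\mathcal N,
\end{equation}
then
\begin{equation}
\boxed{\ M\to M_\theta\in(0,\infty)\quad\text{and}\quad\Pm\to\Pm_\theta\ }
\end{equation}
weakly on $C(\R,\R^d)$, with limits that depend only on $d$, $\alpha$ and
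$\theta$. The measure $\Pm_\theta$ is not Gaussian, and
\begin{equation}\label{AF}
\E_\theta|x_t|^2\sim d\,t\,\big(\tfrac12 d\alpha\,|\ln t|\big)^{2/d}
\qquad\text{as }t\downarrow0 .
\end{equation}
The mass $M_\theta$ is nondecreasing in $\theta$, and
$M_\theta\sim(\frac12d\alpha|\theta|)^{-2/d}$ as $\theta\to-\infty$.
\end{thm}

Thus $m\sim(d\alpha\ln\Lambda)^{-2/d}$ and $M/m\to\infty$. The bare mass has
been traded for the finite parameter $\theta$. The second theorem says that
$M_\theta$ is also the mass that one reads off from spectral lines. Let
$f_\lambda(x)=\lambda^{d/2}f(\lambda x)$.

\begin{thm}\label{t2}
Let $V$ be real, bounded and continuous, and let $\|f\|_2=1$. In the limit
\eqref{traj}, the spectral measure of
$$
\lambda^{-2}\big(H+\lambda^2V(\lambda x)-E(0)\big)
$$
in the state $\Psi_{f_\lambda}$ converges weakly to a probability measure
$\mu_\lambda$, for every $\lambda>0$. As $\lambda\to0$, $\mu_\lambda$
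converges weakly to the spectral measure of $p_x^2/2M_\theta+V(x)$ in the
state $f$.
\end{thm}

Both theorems follow from one differential inequality. Fix times
$t_1,\dots,t_n$ and a \emph{convex} $C^2$ function $o$ on $\R^{dn}$ with
$|\nabla^2o(y)|\le C(1+|y|^2)$. For $T>0$ let
$$
u=\E\,\Oo,\qquad \Oo=o\big(x_{Tt_1}/\sqrt T,\dots,x_{Tt_n}/\sqrt T\big).
$$

\begin{prop}\label{CS}
There is a measurable function $\beta(m)\sim\alpha m^{d/2}$, depending only on
$\alpha$ and $d$, with the following property. Let $N>0$, let $m$ be small
enough (depending on $\alpha$, $o$, the $t_k$ and $N$), and let
\begin{equation}\label{regime}
e^{-m^{-3}}\le\eps\le m^{1000},\qquad \eps\,m^{-1000}\le T\le\eps^{-N}.
\end{equation}
Then $\partial_mu\le0$ and
\begin{equation}\label{cs}
\big|\eps\,\partial_\eps u+\beta(m)\,m\,\partial_mu\big|\le m^{10}\D,
\qquad \D:=1+|m\,\partial_mu| .
\end{equation}
\end{prop}

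It is essential that the error in \eqref{cs} is much smaller than the first
correction to $\beta$, since that correction is not summable along
\eqref{traj}. We have made no effort to optimize exponents.

Section~\ref{sec:net} contains the Gaussian representation. The proof of
Proposition~\ref{CS} then has two parts. In Section~\ref{sec:dom} we show that
the response of $u$ to any local perturbation is \emph{bounded} by its response
to a change of $m$, up to a fixed power of $1/m$. In Section~\ref{sec:rg} we
show that near the cut-off scale the two responses are \emph{proportional}, up
to a high power of $m$. The theorems are deduced in Section~\ref{sec:lim}.

\section{Resistor Networks}\label{sec:net}

In Sections~\ref{sec:net}--\ref{sec:rg} we measure time in units of $\eps$ and
set $b_t=\sqrt{m/\eps}\,x_{\eps t}$. Paths are taken modulo constants. The
reference measure is now standard Wiener measure, with expectation $\E_0$, and
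$W$ becomes $e^{-\eps\tau}w(b_t-b_s,\tau)$, where $\tau=t-s$ and
$$
w(z,\tau)=\frac{\alpha}{(1+\tau)^2}\,e^{-|z|^2/2m(1+\tau)} .
$$
The mass $m$ is always small, and $\rho=\ln(1/m)$. Constants $C,c>0$ do not
depend on $m$, $\eps$, $S$ or $T$.

A \emph{local law} $\El$ on a bounded interval $I$ is obtained by fixing the
path outside $I$ and at its ends, and weighting the Brownian bridge on $I$ with
$$
\exp\iint\kappa(s,t)\,w(b_t-b_s,t-s)\,ds\,dt .
$$
The integral is over all $s<t$ with $s\in I$ or $t\in I$, and $\kappa$ is any
function with $0\le\kappa\le1$. If $\Pm$, or a local law, is conditioned on the
path outside a smaller interval, the result is a local law.

For any of these measures we let $\xi$, given the path, be a Poisson process of
intervals $[s,t]$ with intensity $\kappa\,w(b_t-b_s,\tau)\,ds\,dt$. (For $\Pm$,
$\kappa=e^{-\eps\tau}$.) We call these intervals \emph{lines}. By thinning,
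$\xi$ is dominated by the Poisson process with intensity $\kappa\,w(0,\tau)$.
Expanding the exponential shows that, given $\xi$, the components of the path
are independent and Gaussian, with inverse covariance form
$$
\Ee_\xi(v)=\int\dot v^2+\sum_{[s,t]\in\xi}\frac{(v_t-v_s)^2}{m(1+\tau)} .
$$
This is the energy of a wire to which a resistor is attached for each line.
Under \eqref{W} the Gaussian is centered, and $\dot b$ has covariance
\begin{equation}\label{G}
G=(1+A)^{-1},\qquad
A=\sum_{[s,t]\in\xi}\frac{|1_{[s,t]}\rangle\langle1_{[s,t]}|}{m(1+\tau)},
\qquad 1_U\le G\le1,
\end{equation}
where $U$ is the set of times not covered by any line. The variance of a
component of $b_t-b_s$ is the effective resistance
$R(s,t)=\sup_v(v_t-v_s)^2/\Ee_\xi(v)$, which obeys the triangle inequality.

\begin{lem}\label{mix}
There is an $N_0=N_0(\alpha)$ such that, for small $\eps$ and all $S$, the
following holds. If $F$ and $F'$ depend on the increments in two half-lines at
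distance $n\ge\eps^{-N_0}$, then
$|\Cov(F,F')|\le2\|F\|_2\|F'\|_4\,e^{-n^{1/4}}$.
\end{lem}

\begin{proof}
We use the exchange argument of van den Berg \cite{vdB}. For two independent
copies of $(b,\xi)$ we have $2\Cov(F,F')=\E(F_1-F_2)(F_1'-F_2')$. Mark points
at spacing $3\sqrt n$ in the gap. If one of them is uncovered in both copies,
exchange the increments and the lines to the right of the first such point.
This preserves the measure and changes the sign of the integrand. Hence only
the event that every marked point is covered contributes. In the dominating
Poisson process for the two copies, a given point is uncovered with
probability at least $c\eps^{2\alpha}$, and lines shorter than $\sqrt n$ cover
the marked points independently. The event therefore has probability at most
$\exp(-c\eps^{2\alpha}\sqrt n)+Cn\eps^{-1}e^{-\eps\sqrt n}\le e^{-4n^{1/4}}$.
\end{proof}

The same exchange, applied to a middle piece of two different time intervals,
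shows that the law of $(b,\xi)$ converges locally in total variation as
$S\to\infty$, and that the limit is stationary. The derivatives of $u$ in $m$
and $\eps$ are integrals of covariances. By Lemma~\ref{mix} they converge as
well, locally uniformly.

The next lemma expresses the weakness of the coupling near the cut-off scale.

\begin{lem}\label{rare}
There is a $C_0=C_0(\alpha)$ with the following property. Let $K>0$, let $m$ be
small depending on $K$, and let $\El$ be a local law on $[-r,r]$ with
$r\le m^{-K}$. Then, for all $y\in\R^d$ and $\sigma\ge mr$,
$$
\El\,e^{-|b_0-y|^2/2\sigma}\le C_0(\sigma/r)^{d/2}.
$$
\end{lem}

In particular, if a line of length $\tau$ has an endpoint at distance at least
$r$ from the complement of $I$, where $r\le\min\{\tau,m^{-K}\}$, then for every
local law on $I$
\begin{equation}\label{rar}
\El\,w(b_t-b_s,\tau)\le \alpha C_0\,\tau^{-2}\min\{1,(m\tau/r)^{d/2}\}.
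\end{equation}
Here we used $d\le4$. When integrating \eqref{rar} over $\tau$, we use
$w\le\alpha$ instead for $\tau\le m$.

\begin{proof}
For $r\le1$ the exponent of the weight is at most $4\alpha$, and the claim is
clear. Now let $r>1$ and assume the claim for radii up to $r/100$. The lines
longer than $r/100$ contribute at most $400\alpha$ to the exponent, so we can
remove them at the cost of a factor $e^{400\alpha}$.

Let $X_1$ and $X_2$ be the total lengths of the lines that meet
$[-0.8r,-0.7r]$ and $[-0.3r,-0.2r]$, respectively. The expectation of $X_1X_2$
is an integral over pairs of lines, and \eqref{rar} can be applied to the two
lines successively, each with radius equal to its length. This gives
$\El X_1X_2\le(C\,C_0\,r\,m^{d/2}\rho)^2$. The same holds on the right half.
Except on an event of probability $CC_0^2m^d\rho^2\le m^{d/2}$, therefore, the
uncovered parts $U_-$ of $[-r,0]$ and $U_+$ of $[0,r]$ both have measure at
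least $r/20$.

In that case take $\dot v=1_{U_-}/|U_-|-1_{U_+}/|U_+|$. Then $v$ vanishes
outside $[-r,r]$, $v_0=1$, and the lines carry no energy, so
$\Ee_\xi(v)\le40/r$. The conditional variance of each component of $b_0$ is
thus at least $r/40$. We obtain the bound
$e^{400\alpha}[(40\sigma/r)^{d/2}+m^{d/2}]$. Since $m\le\sigma/r$, this closes
the induction with $C_0=1601\,e^{400\alpha}$.
\end{proof}

Let $I_\ell=[-\ell/2,\ell/2]$. We write $\Delta_\ell$ for the increment of $b$
over $I_\ell$, and $\osc_\ell$ for the diameter of $b(I_\ell)$. For a local law
on $I_\ell$ with $\ell\le m^{-K}$,
\begin{equation}\label{tail}
\El\,1\big(\osc_\ell>|\Delta_\ell|+a\sqrt\ell\,\big)\le m^{-C}e^{-ca^2}.
\end{equation}
Indeed, the lines with only one endpoint in $I_\ell$ contribute at most $C\rho$
to the exponent, and can be removed. Given the other lines, the mean of the
path has diameter $|\Delta_\ell|$, by the maximum principle. Its covariance is
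bounded by that of Brownian motion, so Anderson's inequality applies.

\section{The Response to a Local Perturbation}\label{sec:dom}

From now until the end of Section~\ref{sec:rg} we assume \eqref{regime}. In the
present units $m^{-1000}\le T\le\eps^{-N-1}$, and $\Oo=o(X)$ with
$X_k=\langle h_k,\dot b\rangle=(b_{Tt_k}-b_0)/\sqrt{mT}$ and
$\|h_k\|_2^2\le C/m$.

Let $\B_\ell$ be the space of $O(d)$-invariant Borel functions of the
increments in $I_\ell$. With $F^s$ denoting the translate of $F$ by the time
$s$, define
$$
\Cc(F)=\int_\R\Cov(\Oo,F^s)\,ds,\qquad
\|F\|_*=\sup_{0\le G\le1}(\E_GF^2)^{1/2},
$$
where $\E_G$ is the centered Gaussian for which each component of $\dot b$ has
covariance $G$. Thus $\Cc(F)$ is the response of $u$ to the addition of
$\int F^s\,ds$ to the exponent in \eqref{W}.

\begin{lem}\label{dom}
We have $\partial_mu\le0$. For all $\ell\ge m^{400}$ and $F\in\B_\ell$,
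$$
|\Cc(F)|\le Cm^{-7}\,\ell\,\|F\|_*\,\D .
$$
\end{lem}

\begin{proof}
It suffices to consider finite $S$. The law of $\xi$ has a density proportional
to $(\det G)^{d/2}$ with respect to the dominating Poisson process. Adding a
line $[s,t]$ multiplies this density by $[1+R(s,t)/m(1+\tau)]^{-d/2}$, which is
an increasing function of $\xi$. The comparison theorem of \cite{GeK} states
that two point processes can be coupled with $\xi\subset\xi'$ if their
conditional intensities are ordered whenever the configurations are. It applies
to $\xi$ and to the process $\xi'$ obtained by tilting the law of $\xi$ with
any bounded, positive, increasing function.

Since $o$ is convex, $\phi(\xi)=\E[\Oo|\xi]$ is a decreasing function of $\xi$,
and $|\phi|\le Cm^{-2}$. We tilt with $2\|\phi\|_\infty-\phi$ and call its
expectation $Z$. The tilted density is at most $3$, and
\begin{equation}\label{coup}
\Cov(\phi,\psi)=Z\,\E[\psi(\xi)-\psi(\xi')]\quad\text{for all }\psi,
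\qquad G'\le G .
\end{equation}
Now $m\,\partial_m\ln\det G=\tr(1-G)$. Moreover $\partial_m\phi\le0$, because
$G/m$ decreases with $m$. Therefore
\begin{equation}\label{dm}
-m\,\partial_mu\ge\tfrac d2\,Z\,\E\tr(G-G')\ge0 .
\end{equation}

Let $S_0=\eps^{-N-N_0-2}$. By Lemma~\ref{mix}, the times $|s|>S_0+\ell$
contribute at most $\ell\|F\|_*$ to $\Cc(F)$. If $\ell\ge S_0$, Schwarz's
inequality takes care of the remaining times, so let $\ell<S_0$. Call a
configuration \emph{bad} if some point of $[-3S_0,3S_0]$ lies in more than
$m^{-4}$ lines. The number of lines meeting a unit interval is dominated by a
Poisson variable of mean $C\ln(1/\eps)\le Cm^{-3}$. Hence $\xi'$ is bad with
probability at most $CS_0e^{-m^{-4}}$, which is smaller than any power of
$\eps$. This event also contributes at most $\ell\|F\|_*$ in what follows.

If $\xi'$ is not bad and $I=I_\ell+s$, then $1_IA'1_I\le m^{-5}$. On $L^2(I)$
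we then have
\begin{equation}\label{low}
1_IG1_I\ge1_IG'1_I\ge(1+1_IA'1_I)^{-1}\ge m^5/2 .
\end{equation}
We split
$\Cov(\Oo,F^s)=\Cov(\phi,\E_GF^s)+\E\Cov_G(\Oo,F^s)$.

For the first term, interpolate linearly between $G'$ and $G$. By \eqref{low},
the logarithmic derivative of the Gaussian law on $I$ has $L^2$ norm at most
$Cm^{-5}\tr1_I(G-G')$, and hence
$$
|\E_GF^s-\E_{G'}F^s|\le Cm^{-5}\|F\|_*\tr1_I(G-G') .
$$
Since $\int\tr1_I(G-G')\,ds\le\ell\tr(G-G')$, it follows from \eqref{coup} and
\eqref{dm} that this term contributes at most $Cm^{-5}\ell\|F\|_*\D$.
(Dominating a covariance by that of monotone functions in this way goes back at
least to Newman \cite{New}.)

For the second term, let $X_I$ be the conditional expectation of $X$ under
$\E_G$, given the increments in $I$, and let $\bar o(y)=\E_G\,o(y+X-X_I)$. Then
$\Cov_G(\Oo,F^s)=\Cov_G(\bar o(X_I),F^s)$. As $F$ is even, we may subtract from
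$\bar o$ its Taylor polynomial of first order at $0$. With
$|\nabla^2\bar o(y)|\le C(m^{-1}+|y|^2)$ and \eqref{low} this gives
$$
|\Cov_G(\Oo,F^s)|\le\frac Cm\,\|F\|_*\,\E_G|X_I|^2
\le Cm^{-6}\|F\|_*\sum_k\|1_IGh_k\|_2^2 .
$$
The integral of the last sum over $s$ is at most $C\ell/m$.
\end{proof}

A change of the mass is itself almost a local perturbation. Let
$J_\ell=|\Delta_\ell|^2/\ell^2$. We introduce a symbol $J$, which stands for
$|\dot b|^2$, by setting $\Cc(J)=-2m\,\partial_mu$.

\begin{lem}\label{J}
For $m^{400}\le\ell\le1$ we have $|\Cc(J)-\Cc(J_\ell)|\le m^{-8}\sqrt\ell\,\D$.
\end{lem}

\begin{proof}
Both $\Oo$ and $w$ depend on $m$ only through $b/\sqrt m$, so $-2m\,\partial_m$
acts on them as the derivative in the direction of the path $b$. Write $b$ as
its linear interpolation on a grid of mesh $\ell$, plus bridges. For finite
$S$, integrate by parts in the Gaussian grid increments. Averaging over the
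position of the grid and letting $S\to\infty$, we find
$$
\Cc(J)=\Cc(J_\ell)+\ell^{-1}\Cc(F)+O\big(m^{-2}\sqrt{\ell/T}\,\big).
$$
Here $F$ is the derivative of the exponent in \eqref{W} in the direction of the
bridge on $I_\ell$, and the last term is the derivative of $\Oo$ in the
direction of the bridges. We have
\begin{equation}\label{force}
|\nabla_zw(z,\tau)|\le Cm^{-1/2}(1+\tau)^{-5/2}.
\end{equation}
Sorting the lines by length, we can thus write $F=\sum_{n\ge2}F_n$ with
$F_n\in\B_{2^n}$ and $\|F_n\|_*\le Cm^{-1/2}(2^{-n}\ell)^{3/2}$. Now apply
Lemma~\ref{dom}.
\end{proof}

\section{The Callan--Symanzik Inequality}\label{sec:rg}

The idea is to resample the path on an interval while keeping its total
increment fixed. This does not affect the lines that pass over the interval,
and it hardly affects $\Oo$. If the interval is much longer than the support of
$F$, resampling turns $F$ into a quadratic function of the total increment, up
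to a small remainder. The remainder is then treated in the same way.

Let $\ell_*$ and $L$ be powers of $2$ within a factor $2$ of $m^{-300}$ and
$m^{-1/20}$, respectively. In this section $\ell$ runs through the powers of
$2$ between $1/\ell_*$ and $\ell_*$. For $F\in\B_\ell$ let
$$
\|F\|_\ell=\sup\El|F|+m^3\|F\|_\infty,\qquad
[F]_\ell=\ell\,(1+\ell)^{1/10}\|F\|_\ell,
$$
where the supremum is over all local laws on $I_\ell$. A sum $\sum_\ell F_\ell$
with $F_\ell\in\B_\ell$ is said to have \emph{size} $\sum_\ell[F_\ell]_\ell$. We
write $F\simeq F'$ if $|\Cc(F)-\Cc(F')|\le\rho^Cm^{15}\D$. By Lemma~\ref{dom},
\begin{equation}\label{drop}
|\Cc(F)|\le Cm^{-10}(1+\ell)^{-1/10}[F]_\ell\,\D .
\end{equation}
Large values of the path can be discarded freely. Namely, suppose
$F\in\B_\ell$ is bounded by a polynomial in $1/m$ and $\osc_\ell$, and vanishes
unless $\osc_\ell\ge c\rho\sqrt\ell$. Then $\|F\|_*\le e^{-c'\rho^2}$ by
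Anderson's inequality, and hence $F\simeq0$.

Let $\chi_\ell=1(\osc_\ell\le\rho\sqrt\ell)$. For $n\ge0$, let $\El_\ell^n$ be
the local law on $I_\ell$ with $\kappa=1$ for lines contained in $I_{2^n\ell}$,
and $\kappa=0$ otherwise. As a function of the path outside $I_\ell$,
$\El^n_\ell F$ belongs to $\B_{2^n\ell}$. The numbers and the remainders in
the next three lemmas are built from these objects alone. \emph{In particular,
they do not depend on $\eps$ or on $\Oo$.}

\begin{lem}\label{res}
Let $F\in\B_\ell$ with $\ell\le\ell_*/2$ and $[F]_\ell\le1/m$. Then
$F\simeq\El^1_\ell(\chi_\ell F)+F'$, where $F'$ has size at most
$Cm^{1/4}\rho\,[F]_\ell$.
\end{lem}

\begin{proof}
We may replace $F$ by $\chi_\ell F$. Let $\hat F$ be its conditional
expectation under $\Pm$, given the path outside $I_\ell$. Then
$\Cov(\Oo,F^s-\hat F^s)=0$ unless $I_\ell+s$ contains one of the times
$0,Tt_1,\dots,Tt_n$. In that case, replacing the path on $I_\ell+s$ by a
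straight line makes the covariance vanish, and it changes $\Oo$ by at most
$Cm^{-2}\sqrt{\ell/T}$ in $L^2$. Hence $F\simeq\hat F$.

For $n\ge2$ let $F_n=(\El_\ell^n-\El_\ell^{n-1})F$. Let $\V_n$ be the integral
of $w$ over the lines with one endpoint in $I_\ell$ and the other in
$I_{2^n\ell}\setminus I_{2^{n-1}\ell}$. These have length comparable to
$2^n\ell$, so $0\le\V_n\le C2^{-n}$. With the covariance taken in
$\El_\ell^{n-1}$,
\begin{equation}\label{Fn}
F_n=\Cov(F,e^{\V_n})\big/\El_\ell^{n-1}e^{\V_n}.
\end{equation}
We estimate $F_n$ in two ways.

Since $\sum_n\V_n\le C$, all the $\El^n_\ell$ with $n\ge1$ are comparable, and
$$
|F_n|\le C\,\El^1_\ell\big[(|F|+\|F\|_\ell)\V_n\big]\le C2^{-n}\|F\|_\ell .
$$
We average the middle expression over a local law on $I_{2^n\ell}$. The law
$\El^1_\ell$ depends only on the path in $I_{2\ell}$. We can therefore apply
Lemma~\ref{rare} at the outer endpoint of each line, with $r$ its distance from
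the boundary of $I_{2^n\ell}\setminus I_{2\ell}$. As
$\int_0^1\min\{1,(m/a)^{d/2}\}\,da\le2\sqrt m$, we obtain
\begin{equation}\label{b1}
\|F_n\|_{2^n\ell}\le Cm^{1/2}2^{-n}\|F\|_\ell .
\end{equation}

On the other hand, by \eqref{force}, $\V_n$ differs from a function of the
outside path by at most $Cm^{-1/2}2^{-3n/2}\osc_\ell/\sqrt\ell$. On the support
of $F$ we have $\osc_\ell\le\rho\sqrt\ell$. Moreover, $F_n=0$ unless
$|\Delta_\ell|\le\rho\sqrt\ell$, in which case
$\El^{n-1}_\ell\osc_\ell\le C\rho\sqrt\ell$ by \eqref{tail}. Thus \eqref{Fn}
gives
\begin{equation}\label{b2}
\|F_n\|_\infty\le C\rho\,m^{-1/2}2^{-3n/2}\|F\|_\ell .
\end{equation}

The bound \eqref{b2} holds for all $n\ge2$, also when $\kappa$ is multiplied by
$e^{-\eps\tau}$, as it is in $\hat F$. By Lemma~\ref{dom}, the terms with
$2^n\ell>\ell_*$ in the telescoping series for $\hat F$ contribute at most
$m^{-8}\ell_*^{-1/10}[F]_\ell\,\D$ to $\Cc(\hat F)$. In the rest, replacing
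$e^{-\eps\tau}$ by $1$ produces an error in $\B_{\ell_*}$ that is bounded by
$C\eps\ell_*\ell\|F\|_\ell$. Both errors are negligible, so the lemma holds
with $F'=\sum_{4\ell\le2^n\ell\le\ell_*}F_n$. The bound on its size follows from
$\|F_n\|_{2^n\ell}\le Cm^{1/4}\rho\,2^{-9n/8}\|F\|_\ell$, which is a geometric
mean of \eqref{b1} and \eqref{b2}.
\end{proof}

For bounded $F\in\B_\ell$, the function $\El_\ell^0F$ depends only on
$|\Delta_\ell|$. Define
$$
\nu_\ell(F)=\frac1{2d}\,\E_0\big[(\El^0_\ell F)\,(|\Delta_\ell|^2-d\ell)\big].
$$

\begin{lem}\label{clt}
Let $F\in\B_\ell$ with $\ell\le\ell_*/2L$ and
$a:=\ell(1+\ell)^{1/10}\|F\|_\infty\le m^{-1/2}$. Then
$F\simeq\nu_\ell(F)J_{L\ell}+F'$, where $F'$ has size at most $m^{1/25}a$.
\end{lem}

\begin{proof}
Regard $F$ as an element of $\B_{L\ell}$ and apply Lemma~\ref{res}. The
remainder has size at most $Cm^{1/4}\rho L^{11/10}a$. In the main term we may
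assume that $z=\Delta_{L\ell}/\sqrt{L\ell}$ satisfies $|z|\le\rho/2$, and then
$\chi_{L\ell}$ can be omitted by \eqref{tail}. It remains to evaluate
$\El^1_{L\ell}F$.

Under this law, the expected number of lines with exactly one endpoint in
$I_\ell$ is at most $Cm^{1/2}\rho$. The same bound holds for the expected
number with exactly one endpoint in $I_{L\ell}$, and for the expected fraction
of $I_{L\ell}$ that is covered. All three follow by integrating \eqref{rar},
with $r$ the smaller of $\tau$ and the distance of the inner endpoint from the
boundary of $I_{L\ell}$.

Conditioning on the absence of a class of lines amounts to setting $\kappa=0$
on that class. By the first bound we can therefore replace $F$ by
$\El^0_\ell F=:f(\Delta_\ell/\sqrt\ell)$, with an error
$Cm^{1/2}\rho\|F\|_\infty$. By the other two, with probability at least
$1-Cm^{1/4}\rho$ no line leaves $I_{L\ell}$ and the covered length is at most
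$m^{1/4}L\ell$. Given such lines, \eqref{G} shows that the covariance matrix of
$(\Delta_\ell,\Delta_{L\ell})$, before conditioning on $\Delta_{L\ell}$,
differs from the Brownian one by at most $m^{1/4}L\ell$ in each entry. The
conditional law of $\Delta_\ell$ is then within $CL\rho\,m^{1/4}$ of the
Brownian one in total variation. With $\gamma$ the standard Gaussian measure
and $q=L^{-1/2}$, we conclude that
$$
\El^1_{L\ell}F=\int f\big(qz+\sqrt{1-q^2}\,y\big)\,d\gamma(y)
+O(m^{1/6})\|F\|_\infty .
$$
The integral is even in $q$, and its fourth derivative in $q$ is at most
$C\rho^4\|F\|_\infty$ for $|q|\le1/2$. Since $f$ is radial, Mehler's formula
shows that the integral equals
$$
\int f\,d\gamma+\frac{|z|^2-d}{2dL}\int f(y)(|y|^2-d)\,d\gamma(y)
+O(\rho^4L^{-2})\|F\|_\infty .
$$
Up to a constant, which $\Cc$ ignores, the first two terms are
$\nu_\ell(F)J_{L\ell}$. The error belongs to $\B_{2L\ell}$ and has size at most
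$C\rho^4L^{-9/10}a$.
\end{proof}

\begin{lem}\label{step}
Let $F\in\B_\ell$ with $[F]_\ell\le1$. Then $F\simeq\nu(F)J+F'$, where $F'$ has
size at most $m^{1/30}[F]_\ell$ and $|\nu(F)|\le C\ell\|F\|_\ell$. If
$\ell\le\ell_*/4L$, then $\nu(F)=(1+O(m))\,\nu_{2\ell}(\chi_\ell F)$.
\end{lem}

\begin{proof}
If $\ell>\ell_*/4L$, then $F\simeq0$ by \eqref{drop}, and we set $\nu(F)=0$.
Otherwise we apply Lemma~\ref{res}, and then apply Lemma~\ref{clt} to
$\El^1_\ell(\chi_\ell F)\in\B_{2\ell}$, which is bounded by $\|F\|_\ell$. Since
$\El^0_{2\ell}\El^1_\ell=\El^0_{2\ell}$, this gives
$F\simeq\nu J_{2L\ell}$ plus a remainder of size $Cm^{1/25}[F]_\ell$, where
$\nu=\nu_{2\ell}(\chi_\ell F)$ and $|\nu|\le C\ell\|F\|_\ell$.

For $\ell'\le2\ell$ we now apply Lemma~\ref{clt} to $\nu J_{\ell'}$, restricted
to $|\Delta_{\ell'}|\le\rho\sqrt{\ell'}$. As $\nu_{\ell'}(J_{\ell'})=1$, we get
$\nu J_{L\ell'}\simeq(1+O(m))\,\nu J_{\ell'}$ plus a remainder of size
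$C\rho^2m^{1/25}[F]_\ell$. A bounded number of such steps leads down to a scale
$\ell'<L/\ell_*$, where $J_{\ell'}\simeq J$ by Lemma~\ref{J}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{CS}]
Let $w'$ be the derivative of $w$ in its second argument. By \eqref{W},
$\eps\,\partial_\eps u$ is the value of $\Cc$ on
$\int_0^\infty e^{-\eps\tau}w'(\Delta_\tau,\tau)\,d\tau$. We have
$|w'(z,\tau)|\le C(1+\tau)^{-3}e^{-|z|^2/4m(1+\tau)}$. By Lemma~\ref{dom},
therefore, this integral is $\simeq\sum_\ell Q_\ell$, with
$$
Q_\ell=\int_{\ell/8}^{\ell/4}w'(\Delta_\tau,\tau)\,d\tau\in\B_\ell .
$$
Lemma~\ref{rare} gives $\ell\|Q_\ell\|_\ell\le Cm^{d/2}/(1+\ell)$, so the sum
has size at most $Cm^{d/2}\rho$.

We apply Lemma~\ref{step} to each term, then to each term of the remainder, and
so on. After $900$ rounds the remainder has size at most $m^{30}$, and is
negligible by \eqref{drop}. Hence $\sum_\ell Q_\ell\simeq\frac12\beta J$, which
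is \eqref{cs}. By construction $\beta$ is a measurable function of $m$ that
does not depend on $\eps$ or $\Oo$, and
$$
\tfrac12\beta=\sum_\ell\nu_{2\ell}(Q_\ell)+o(m^{d/2}).
$$

To evaluate the sum, let $\nu^0$ be defined like $\nu_{2\ell}$, but with the
Brownian bridge in place of $\El^0_{2\ell}$. The exponent of the weight in
$\El^0_{2\ell}$ is at most $C\ell^2$. Together with the bound on
$\|Q_\ell\|_\ell$, this gives
$$
|\nu_{2\ell}(Q_\ell)-\nu^0(Q_\ell)|\le Cm^{d/2}\min\{\ell^2,\ell^{-1}\}.
$$
For fixed $\ell$ the left side is $o(m^{d/2})$. Indeed, the exponent is
bounded, and its expectation tends to zero with $m$, both for the bridge and
for Brownian motion tilted with $e^{-|\Delta_\tau|^2/4m(1+\tau)}$. In either
case the variance of almost every increment stays bounded below. By dominated
convergence we may thus replace $\nu_{2\ell}$ by $\nu^0$. A Gaussian integration
shows that $\nu^0(w'(\Delta_\tau,\tau))=\psi'(\tau)$, where
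$$
\psi(\tau)=\frac\alpha2\,\frac{\tau^3}{(1+\tau)^2}\,
\frac{[m(1+\tau)]^{d/2}}{[\tau+m(1+\tau)]^{1+d/2}} .
$$
Therefore $\sum_\ell\nu^0(Q_\ell)=\psi(\ell_*/4)-\psi(1/8\ell_*)
\sim\frac12\alpha m^{d/2}$.
\end{proof}

\section{$\Lambda\to\infty$}\label{sec:lim}

We return to the original units, in which the wire has resistance $1/m$ per
unit time and a line has resistance $\tau+\eps$. For some small $m_1$, let
$$
Y(m)=\int_m^{m_1}\frac{d\mu}{\mu\,\beta(\mu)},\qquad
\zeta=\ln\Lambda^2,\qquad\theta=\zeta-Y(m),
$$
and regard $u$ and $M$ as functions of $(\zeta,\theta)$. Then $Y$ has the
asserted asymptotics, and Proposition~\ref{CS} implies that
$$
\partial_\theta u\le0,\qquad
|\partial_\zeta u|\le(Y+1)^{-2}\big(1+|\partial_\theta u|\big).
$$
We integrate along nearby curves, in the manner of Aizenman and Grimmett
\cite{AG}. Fix $\theta$ and put $\eta=1/(\zeta-\theta)$. As long as
\eqref{regime} holds, $u(\zeta,\theta-\eta)+\eta$ decreases with $\zeta$ and
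$u(\zeta,\theta+\eta)-\eta$ increases. For $\zeta'\ge\zeta$, therefore,
\begin{equation}\label{sand}
u(\zeta,\theta+\eta)-2\eta\le u(\zeta',\theta)\le u(\zeta,\theta-\eta)+2\eta .
\end{equation}
Note that if \eqref{regime} holds at $\zeta$ with $|\theta|$ bounded and $\zeta$
large, it continues to hold, because $m$ is comparable to $\zeta^{-2/d}$.

Summing the second and fourth cumulants of the increments with the aid of
Lemma~\ref{mix}, and using \eqref{mass}, we find an $N_1=N_1(\alpha)$ such that
\begin{equation}\label{lln}
\frac{\E|x_T|^2}{T}=\frac dM+O(\eps),\qquad
\frac{\E|x_T|^4}{T^2}=\frac{d(d+2)}{M^2}+O(\eps)
\qquad\text{for }T\ge\eps^{-N_1}.
\end{equation}
On each interval $[\zeta,\zeta+1]$ we apply the monotonicity above to
$o(y)=|y|^2/d$ and $T=e^{N_1(\zeta+1)}$. The errors in \eqref{lln} add up to
less than $\eta$. Thus \eqref{sand} also holds for $u=1/M$.

\medskip\noindent{\it Short times.} Let $\theta$ be in a bounded set. For small
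$\delta$ take $T=\delta$, and choose $\zeta$ such that
$\eps=\delta|\ln\delta|^{-2001}$. Then \eqref{regime} holds, and
$1/m\sim(\frac12d\alpha|\ln\delta|)^{2/d}$. Since $R(0,\delta)\le\delta/m$,
\eqref{sand} gives
\begin{equation}\label{four}
\E|x_\delta|^4\le C\delta^2|\ln\delta|^{4/d}
\end{equation}
for all larger cut-offs. For smaller ones \eqref{four} follows directly from
$R(0,\delta)\le\delta/m$.

At the cut-off $\zeta$ there is a matching lower bound on $R$. Let $U'$ be the
part of $[0,\delta]$ not covered by lines shorter than $\delta/m^2$. Since
$\delta/\eps$ is at most a power of $1/m$, \eqref{rar} gives
$\E|U'|\ge\delta(1-Cm^{d/2}\rho)$. The trial function $\dot v=1_{U'}/m$ shows
that
$$
R(0,\delta)\ge2(v_\delta-v_0)-\Ee_\xi(v)
\ge\frac{|U'|}m-\frac{\delta^2}{m^2}\sum\frac1\tau,
$$
where the sum is over the longer lines that meet $[0,\delta]$. By Poisson
domination its expectation is at most $Cm^2/\delta$. Hence
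$\E R(0,\delta)\sim\delta/m$. By \eqref{sand},
\begin{equation}\label{two}
\E|x_\delta|^2\sim d\,\delta\,\big(\tfrac12d\alpha|\ln\delta|\big)^{2/d}
\qquad\text{as }\delta\to0,
\end{equation}
uniformly in all larger cut-offs.

\medskip\noindent{\it Convergence.} By \eqref{sand},
$\limsup_\zeta u(\zeta,\theta)\le\liminf_\zeta u(\zeta,\theta')$ whenever
$\theta'<\theta$. The upper and lower limits are finite, monotone functions of
$\theta$. They therefore agree, and are continuous, outside a countable set. At
such a point $u$ converges in the limit \eqref{traj}, by monotonicity in
$\theta$.

We apply this to $1/M$, and with $T=1$ and rational $t_k$ to $|y|^2$ and to the
convex functions $g(y)+C_g|y|^2$, where $g$ runs through a countable dense
subset of $C_c^\infty$. Let $\mathcal N$ be the union of the exceptional sets.
The measures $\Pm$ are tight by \eqref{four} and Kolmogorov's criterion, so
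they converge for $\theta\notin\mathcal N$. Equation \eqref{AF} follows from
\eqref{two} and \eqref{four}.

\medskip\noindent{\it The mass is positive and finite.} By the triangle
inequality for $R$,
\begin{equation}\label{sub}
1/M\le\E R(0,T)/T\qquad\text{for all }T>0,
\end{equation}
so $M_\theta>0$ by \eqref{four}.

For the upper bound, fix a small $\delta$. By \eqref{two} and \eqref{four},
$R(0,\delta)\ge\delta$ with probability at least $2c>0$, uniformly in large
$\Lambda$. By Kolmogorov's criterion, $\E\sup_{|s|\le\delta'}|x_s|^2\to0$
uniformly as $\delta'\to0$. For a suitable $\delta'$, therefore, with
probability at least $c$ we have in addition
$$
R(0,s)\le\delta/9,\qquad R(\delta-s,\delta)\le\delta/9
\qquad\text{for }0\le s\le\delta' .
$$
Call the interval $[0,\delta]$ good in this case. There is then a potential $v$
with $v_0=0$, $v_\delta=1$ and $\Ee_\xi(v)\le1/\delta$, and it varies by at most
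$1/3$ within distance $\delta'$ of either end. Let $\tilde v$ equal
$\min\{1,(3v-1)_+\}$ on $[0,\delta]$, $0$ to the left and $1$ to the right. Its
energy in the wire and in the lines shorter than $\delta'$ is located in
$[0,\delta]$, and is at most $9/\delta$.

Now add these functions over the good intervals among $n$ consecutive ones. The
total drop has expectation at least $cn$. The total energy is at most
$9n/\delta+\sum(2+\tau/\delta)^2/\tau$, where the sum is over the lines longer
than $\delta'$ that meet $[0,n\delta]$. By Poisson domination it has
expectation at most $Cn$. Schwarz's inequality gives
$\E R(0,n\delta)\ge(cn)^2/Cn$. Hence $M$ is bounded uniformly in $\Lambda$.

If $\theta$ is very negative, we can use \eqref{sand} for $1/M$ from the cut-off
at which $\eps=m^{1001}$. There $Y(m)\sim|\theta|$. By \eqref{rar} and the
factor $e^{-\tau}$ in \eqref{W}, a given time is covered with probability
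$o(1)$, so $M\sim m$ by \eqref{G}. This proves the stated asymptotics of
$M_\theta$.

\medskip\noindent{\it The limit is not Gaussian.} Let $D$ be a small compact
neighborhood of $(0,\delta)$ in the $(s,t)$-plane, and let $n_D$ be the number
of lines in $D$. Its second moment is bounded uniformly in $\Lambda$.
Conditioning once on the path and once on the lines, we get
$$
\iint_D\E\big[e^{iPx_\delta}W(x_t-x_s,t-s)\big]ds\,dt
=\E\big[n_D\,e^{-P^2R(0,\delta)/2}\big]
\le C\big(\E\,e^{i\sqrt2Px_\delta}\big)^{1/2}.
$$
The inequality between the outer terms passes to the limit. Suppose that
$\Pm_\theta$ is Gaussian, and let $\sigma>0$ be the variance of a component of
$x_\delta$. The right side is then $Ce^{-\sigma P^2/2}$. The left side is at
least $ce^{-\sigma'P^2/2}$ with $\sigma'<\sigma$, because $W$ is a Gaussian in
$x_t-x_s$, which is correlated with $x_\delta$. For large $P$ this is a
contradiction. The proof of Theorem~\ref{t1} is complete.

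\begin{proof}[Proof of Theorem~\ref{t2}]
For large $T$, apply \eqref{sand} to $o(y)=|y|^4$, starting from the cut-off
with $e^{N_1\zeta}=T$. Since $\E|x_T|^4=d(d+2)\E R(0,T)^2$, \eqref{lln} and
Theorem~\ref{t1} give
$$
\limsup_{T\to\infty}\,\limsup_{\Lambda\to\infty}\,\E R(0,T)^2/T^2\le M_\theta^{-2}.
$$
Together with \eqref{sub}, this shows that $R(0,T)/T\to1/M_\theta$ in $L^2$, in
the same order of limits. Given the lines, the path is a centered Gaussian
whose covariance is determined by $R$. By stationarity, the
finite-dimensional distributions of $\lambda x_{t/\lambda^2}$ under
$\Pm_\theta$ therefore converge, as $\lambda\to0$, to those of Brownian motion
with variance $|t|/M_\theta$. By \eqref{four} and the triangle inequality,
$\E_\theta|x_t|^4\le C\max\{t^2,|t|^{3/2}\}$, so the convergence holds weakly
on path space.

By \eqref{FK}, the Laplace transform at $t$ of the spectral measure in the
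theorem is the expectation of
$$
\int_{\R^d}\overline{f(x)}\,e^{-\int_0^tV(x+\omega_s)ds}f(x+\omega_t)\,dx,
\qquad\omega_s=\lambda x_{s/\lambda^2}.
$$
This is a bounded continuous function of $\omega$. Its expectation converges as
$\Lambda\to\infty$, and the limit tends to $1$ as $t\to0$. As $\lambda\to0$ the
limit tends to $\langle f|e^{-t(p_x^2/2M_\theta+V)}f\rangle$, by the
Feynman--Kac formula. The continuity theorem for Laplace transforms gives both
claims.
\end{proof}

\section{Outlook and Open Problems}\label{sec:end}

Our results leave several natural questions unanswered.

$\bullet$ Conjecture: The set $\mathcal N$ is empty, and $M_\theta$ takes every
value in $(0,\infty)$. A point of $\mathcal N$ would be a first order
transition in the continuum theory. Excluding it seems to require a version of
Lemma~\ref{mix} that is uniform in $\Lambda$.

$\bullet$ Theorem~\ref{t2} shows that the spectral weight concentrates at the
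Schr\"odinger levels. It does not rule out additional levels of vanishing
weight. To obtain the identity of \cite{LS} for the bottom of the spectrum in
the continuum theory, one needs a lower bound on $E(P)-E(0)$ that is uniform in
$\Lambda$. The singularity of the Coulomb potential should also be admissible.

$\bullet$ The relativistic polaron of \cite{Gr} is critical in three
dimensions. Second order perturbation theory suggests that it, too, becomes
asymptotically free if the kinetic energy is multiplied by a constant of order
$\sqrt{\ln\Lambda}$. Its path measure is again a mixture of Gaussians, but the
paths jump, and Lemmas~\ref{dom} and~\ref{clt} would have to be replaced.

$\bullet$ We have used the Gaussian form of the cut-off in \eqref{ham}. Other
cut-offs should lead to the same family $\Pm_\theta$. Can this be shown when
$W$ is not a positive mixture of Gaussians, so that the FKG property is lost?

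\end{document}
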